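\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\a{{\mathfrak a}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\n{{\mathfrak n}}
\def\q{{\mathfrak q}}
\def\Ad{\operatorname{Ad}}
\def\Aut{\operatorname{Aut}}
\def\Pic{\operatorname{Pic}}
\def\res{\operatorname{res}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
\def\li{\operatorname{li}}
\def\bs{\backslash}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CE{{\cal E}}
\def\CO{{\cal O}}
\def\CX{{\cal X}}
\def\1{{\bf 1}}
\def\eps{\varepsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\ph{\varphi}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
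\pagestyle{myheadings}\markright{CLASS NUMBERS}
\title{Class numbers and closed geodesics in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\newpage

\section*{Introduction}
In 1982, Sarnak \cite{Sa} read the prime geodesic theorem of the modular surface as an asymptotic formula for the class numbers of real quadratic orders, arranged by the size of their units. The same problem in degree $n$ leads to the lattice $\SL_n(\Z)$, and each signature of number fields belongs to one conjugacy class of Cartan subgroups of $\SL_n(\R)$. Working with cocompact lattices instead, Deitmar \cite{D02,D04,D09} solved it in prime degree, and Deitmar and Pavey \cite{DP} for totally complex quartic fields, in both cases under local restrictions on the orders. The unrestricted problem was solved for complex cubic fields by Deitmar and Hoffmann \cite{DH}, for totally real cubic fields by Deitmar, Gon and Spilioti \cite{DGS}, and for all totally real fields by Dang and Li \cite{DL}. To our knowledge it has remained open for every signature of degree at least four with a complex place.

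This paper solves it in all degrees and signatures, with a power saving in the remainder (Theorem \ref{orders}). In unit rank one the result concerns class numbers alone. For instance, summing over the orders in totally complex quartic fields without real quadratic subfield, and writing $R$ for the regulator, we get
$$
\sum_{R(\CO)\le x}h(\CO)=\frac12\li(e^{4x})+O(e^{(4-\delta)x}).
$$
We also treat Picard groups in all degrees, and the class numbers of the fields themselves when these are cubic or totally complex quartic (Theorem \ref{fields}). For real quadratic fields the latter is due to Raulf \cite{Ra}. For maximal orders in the remaining signatures we lack a squarefree sieve and make no claim.

These formulas come from a prime geodesic theorem for an arbitrary irreducible lattice $\Ga$ in a semisimple group $G$ and an arbitrary Cartan subgroup (Theorem \ref{PGT}). It includes the equidistribution of holonomy and of the compact orbits. Theorems of this kind were known in rank one \cite{SW,MMO}, for cocompact lattices \cite{D04,D09,GGW,DL}, for $\SL_3(\Z)$ as cited above, and for subgroups of finite index in $\SL_n(\Z)$ with the split Cartan subgroup \cite{DL}.

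The guiding idea is taken from Deitmar's paper on holomorphic torsion \cite{D11} and the Lefschetz formula behind it \cite{D07}. Test functions supplied by spectral theory, such as heat kernels, mix the Cartan subgroups, and for us this would mix the signatures. So one prescribes the orbital integrals and asks them to vanish on all Cartan subgroups but one. In \cite{D07,D11} this is achieved by spreading a function on a Levi subgroup over its conjugates, following Juhl \cite{Ju}, and by using an Euler--Poincar\'e function on the Levi subgroup. The outcome is an exact formula for compact quotients. For noncompact quotients we only ask for the leading term. We spread a function from the Cartan subgroup itself, and in place of the Euler--Poincar\'e function we cut out thin neighbourhoods of the walls, which are estimated by positivity. By adding some more walls we make the test function vanish on all elements of $\Ga$ that lie in a rational parabolic subgroup. Functions with this vanishing property were used in \cite{DH}.

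The remaining difficulty is that compact orbits reach far into the cusps, where pointwise estimates for the kernel deteriorate exponentially. However, a closed geodesic of length $t$ on such an orbit stays at depth $O(t)$, and this part of $\Ga\bs G$ is covered by polynomially many unit balls. On each ball the loss is compensated by the small volume of the ball. The exponential decay of matrix coefficients therefore prevails, and we need neither Eisenstein series nor Arthur's trace formula. Counting by means of mixing goes back to Margulis, and nets of polynomial size in a thin part were used for moduli space by Eskin and Mirzakhani \cite{EM}.

\section{Notation}
Throughout, $G$ is a connected semisimple linear Lie group of dimension $d$ without compact factors, and $\Ga\subset G$ is an irreducible lattice. It may have torsion and need not be uniform. We fix a Haar measure on $G$ and write $\mu$ for the invariant probability measure on $\Ga\bs G$. We also fix a left invariant Riemannian metric and let $U_t$ be the closed ball of radius $t$ about the unit. Then $U_t^{-1}=U_t$ and $U_tU_{t'}\subset U_{t+t'}$.

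Let $H$ be a Cartan subgroup with Lie algebra $\h$, and let $\q$ be the $H$-stable complement of $\h$ in $\g$. The group $H$ is abelian and splits as $H=AB$, with $A=\exp\a$ the split component and $B$ compact. We put $H_1=\{\exp Z:Z\in\h,\ |Z|\le1\}$. A Haar measure on $H$ is fixed, and $H\bs G$ carries the quotient measure. Viewing the roots as characters $\alpha:H\to\C^\times$, define
$$
D(h)=\prod_\alpha|1-\alpha(h)|,\qquad J(h)=\prod_\alpha\max(1,|\alpha(h)|).
$$
An element $h$ is \emph{regular} if $D(h)\ne0$. The function $J$ is $B$-invariant, and $\log J\circ\exp$ is a norm on $\a$. We have $D\ll J$ and $J(h)^{1/d}\ll\|\Ad h\|\ll J(h)$.

Let $\CE$ be the set of pairs $(F,h)$, where $F=\Ga\bs\Ga xH$ is a compact $H$-orbit and $h\in H$ is a regular element fixing the points of $F$. We call $h$ a \emph{period} of $F$. The orbit inherits a measure from $H$. The element $\ga_{F,h}=xhx^{-1}$ of $\Ga$ is well defined up to conjugacy. It represents a family of closed geodesics, whose length vector and holonomy are the $A$-part and the $B$-part of $h$.

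Let $(\omega,V_\omega)$ be a finite dimensional unitary representation of $\Ga$ with finite image, and let $\pi$ be the right regular representation on $L^2(\Ga\bs G,\omega)$. We use the decay of matrix coefficients in the following form. There are $\kappa>0$ and $\ell\ge1$ such that
\begin{equation}\label{decay}
|\langle\pi(g)v,w\rangle|\ll\|\Ad g\|^{-\kappa}S(v)S(w)
\end{equation}
for all smooth vectors $v,w$ orthogonal to the $G$-invariants, where $S$ is the $L^2$-Sobolev norm of order $\ell$. By \cite[\S3]{KaSp} or \cite[\S3]{KM} this follows from a spectral gap for each simple factor of $G$. Such a gap holds for every irreducible lattice, in particular for $\ker\omega$; see \cite{KM,KS}.

Exponents and implied constants may depend on $G,\Ga,H$ and on the constants in (\ref{decay}), also for trivial $\omega$. If $G$ is simple of real rank at least two, property (T) makes them independent of $\omega$.

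\begin{lemma}\label{double}
For $h\in H$ and $0<t\le5$ we have $\vol(U_thU_t)\ll t^dJ(h)$.
\end{lemma}

\prf Put $X=U_t$ and $Y=hU_th^{-1}$. An element $xy\in XY$ equals $(xw)(w^{-1}y)$ for every $w\in X\cap Y$. Hence $\1_{X^2}*\1_{Y^2}\ge\vol(X\cap Y)$ on $XY$, and integration gives
$$
\vol(XY)\vol(X\cap Y)\le\vol(U_{2t})^2\ll t^{2d}.
$$
The set $X\cap Y$ contains $\exp Z$ whenever $Z$ and $\Ad(h^{-1})Z$ have length at most $t$. The root space decomposition therefore shows that $\vol(X\cap Y)\gg t^d/J(h)$.
\qed

\section{The truncated trace}
\subsection{The cusps}
A proper parabolic subgroup with unipotent radical $N$ is called \emph{rational} if $\Ga\cap N$ is a lattice in $N$. An element of $\Ga$ is called \emph{cuspidal} if it lies in such a subgroup.

\begin{lemma}\label{cusps}
There are $c,C>0$ and compact sets $\Omega_L\subset\Ga\bs G$, $L\ge1$, with the following properties.
\begin{enumerate}
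\item[(a)] $\Omega_L$ is covered by $O(L^d)$ sets $\Ga xU_1$.
\item[(b)] The complement of $\Omega_L$ has measure $O(e^{-cL})$.
\item[(c)] If $\ga\in\Ga$ is not cuspidal and $L\ge C(1+\log\|\Ad(x^{-1}\ga x)\|)$, then $\Ga x\in\Omega_L$.
\end{enumerate}
\end{lemma}

\prf If $\Ga$ is uniform, take $\Omega_L=\Ga\bs G$.

Suppose next that $G$ has real rank one. By \cite{GR}, the locally symmetric space is the union of a compact set and finitely many cusps. These are quotients of disjoint horoballs by their stabilizers, which lie in rational parabolic subgroups. Let $\Omega_L$ lie over the points of depth at most $L$. The cross sections of a cusp have bounded diameter and exponentially decreasing volume, which gives (a) and (b). An element which does not stabilize a horoball moves its points of depth $>L$ by more than $L$. This is (c).

In the remaining case we may pass to the adjoint group. By Margulis' theorem \cite{Ma} it has a $\Q$-structure for which $\Ga$ is arithmetic. Let $A_0$ be the connected real group of a maximal $\Q$-split torus. Reduction theory \cite{Bo} shows that every point of $\Ga\bs G$ has a representative in one of finitely many rational translates of a Siegel set. Such a representative has the form
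$$
x=qau,
$$
where $q$ is in a finite set of rational points, $u$ is in a fixed compact set, and all simple roots are bounded below on $a\in A_0$. Let $\Omega_L$ be the image of the part of these Siegel sets where $|\log a|\le L$. Then (a) is clear. Assertion (b) holds since the Haar density in Siegel coordinates decreases exponentially in $|\log a|$.

For (c), let $L$ be large and $\Ga x\notin\Omega_L$. After conjugating $\ga$ we may assume that $x=qau$ and $a^\alpha\ge e^{c'L}$ for a simple root $\alpha$, with $c'>0$ fixed. Let $P$ be the maximal parabolic subgroup attached to $\alpha$, let $\n$ be its nilradical, and let $v$ be a rational generator of $\wedge^{\dim\n}\n\subset\wedge^{\dim\n}\g$, of weight $\lambda$. The stabilizer of the line through $v$ is $P$. In the representation generated by $v$, the weight $\lambda$ occurs only on this line. Every other weight $\lambda'$ differs from $\lambda$ by a nonempty sum of roots of $\n$, so that $a^{\lambda-\lambda'}\gg a^\alpha$.

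Put $\ga'=q^{-1}\ga q$. The weight components of $\ga'v$ lie in a fixed lattice. If $\ga$ is not cuspidal, then $\ga'\notin P$, and a component of weight $\lambda'\ne\lambda$ is nonzero. Thus
$$
e^{c'L}\ll|a^{-1}\ga'av|\ll\|\Ad(x^{-1}\ga x)\|^d.
$$
This proves (c).
\qed

\begin{lemma}\label{walls}
Let $\ga=xhx^{-1}\in\Ga$ with $h\in H$ regular. The orbit $\Ga\bs\Ga xH$ is compact if and only if $\ga$ is not cuspidal. There is a finite set $\CX$ of characters $H\to\C^\times$ with nonzero differential, containing the roots and independent of $\ga$, such that $\chi(h)=1$ for some $\chi\in\CX$ whenever $\ga$ is cuspidal.
\end{lemma}

\prf The set $\Ga G_\ga$, where $G_\ga$ is the centralizer, is the preimage of a subset of $\Ga$ under $g\mapsto g\ga g^{-1}$ and hence is closed. Since $xHx^{-1}$ is open in $G_\ga$, the orbit is closed as well. If $\ga$ is not cuspidal, Lemma \ref{cusps}(c) applies to all points of $xH$ with the same $L$, so the orbit is compact.

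Now let $\ga$ lie in a rational parabolic subgroup with unipotent radical $N$. Being semisimple, $\ga$ lies in a Levi subgroup. The latter is the centralizer of a one parameter group $a_t$ with $a_t^{-1}na_t\to1$ for $n\in N$ as $t\to\infty$. Taking $1\ne n\in\Ga\cap N$ we see that $\Ga a_t$ leaves every compact set. As $a_t$ commutes with $\ga$, it lies in $xHx^{-1}$. So the orbit is not compact.

The abelian group $xHx^{-1}$ then lies in the Levi subgroup and normalizes $N$. Its determinant on the Lie algebra of $N$ is a product $\chi$ of distinct roots, and $\chi$ is not constant along $x^{-1}a_tx$. Since $\ga$ normalizes the lattice $\Ga\cap N$, we have $\chi(h)^2=1$. We let $\CX$ consist of the roots and the squares of all products of distinct roots with nonzero differential.
\qed

\subsection{The spectral side}
Fix $h_0\in H$ and write $J=J(h_0)$. All estimates will be uniform in $h_0$. By Lemma \ref{cusps} there is $L\asymp1+\log J$ such that $\Omega=\Omega_L$ satisfies
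\begin{equation}\label{support}
\ga\text{ not cuspidal},\quad x^{-1}\ga x\in U_5h_0U_5\quad\Longrightarrow\quad\Ga x\in\Omega.
\end{equation}
For bounded measurable functions $f$ on $G$ and $\psi$ on $\Ga\bs G$, with $f$ of compact support, define the \emph{truncated trace}
$$
T_\omega(f,\psi)=\int_\Omega\psi(x)\sum_{\ga\in\Ga}\tr\omega(\ga)\,f(x^{-1}\ga x)\,dx.
$$
If $\omega$ is the trivial character and $\psi=1$, we write $T(f)$. For $0<\eta\le1$ choose a smooth function $k\ge0$ supported in $U_\eta$, with $k(g^{-1})=k(g)$ and integral one, whose derivatives up to order $\ell$ are $O(\eta^{-d-\ell})$.

\begin{proposition}\label{trace}
There is $\sigma>0$ such that the following holds with $\eta=J^{-\sigma}$. If $f$ is supported in $U_5h_0U_5$ and $|\psi|\le1$, then
$$
T_\omega(k*f*k,\psi)=\dim V_\omega^\Ga\ \mu(\psi)\int_Gf+O\Big(\eta\dim\omega\int_G|f|\Big).
$$
For every compact set $X\subset U_4h_0U_4$ we have $T(\1_X)\ll\vol(U_\eta XU_\eta)$.
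\end{proposition}

\prf For $x\in G$ and a unit vector $v\in V_\omega$ let
$$
k_{x,v}(z)=\sum_{\ga\in\Ga}k(x^{-1}\ga z)\,\omega(\ga^{-1})v.
$$
This is a smooth vector of $L^2(\Ga\bs G,\omega)$. Let $v$ run through an orthonormal basis. Unfolding gives
$$
\sum_\ga\tr\omega(\ga)\,(k*f*k)(x^{-1}\ga x)=\sum_v\langle\pi(f)k_{x,v},k_{x,v}\rangle.
$$
The $G$-invariants are the constant functions with values in $V_\omega^\Ga$. They contribute $\dim V_\omega^\Ga\int f/\vol(\Ga\bs G)$.

For the rest we use (\ref{decay}). Let $m(x)$ be the number of $\ga\in\Ga$ with $x^{-1}\ga x\in U_2$. The derivatives of $k_{x,v}$ are bounded by a multiple of $\eta^{-d-\ell}\sum_\ga\1_{U_1}(x^{-1}\ga z)$. By unfolding, the square of the $L^2$-norm of this sum is at most $\vol(U_1)m(x)$. So the rest is
$$
\ll\dim\omega\ \eta^{-2d-2\ell}J^{-\kappa/d}\,m(x)\int_G|f|.
$$

We claim that the integral of $m$ over any set $\Ga x_0U_1\subset\Ga\bs G$ is at most $\vol(U_5)$. Let $m_0$ be the number of $\ga$ with $x_0^{-1}\ga x_0\in U_4$. Then $m\le m_0$ on this set. On the other hand, the map $U_5\to\Ga\bs G$, $u\mapsto\Ga x_0u$, covers each point $\Ga x_0u$ with $u\in U_1$ at least $m_0$ times, namely at the elements $x_0^{-1}\ga x_0u$. So the set has volume at most $\vol(U_5)/m_0$, which proves the claim.

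By Lemma \ref{cusps}(a) we get $\int_\Omega m\ll L^d$. Together with Lemma \ref{cusps}(b), this proves the first formula with
$$
L^d\eta^{-2d-2\ell}J^{-\kappa/d}+e^{-cL}
$$
in place of $\eta$ in the remainder. For small $\sigma$ this quantity is $O(\eta)$.

The second assertion follows from the first, because $\1_X\le k*\1_{U_\eta XU_\eta}*k$.
\qed

\section{The prime geodesic theorem}
For a bounded Lipschitz function $\psi$ on $\Ga\bs G$ let $\|\psi\|$ be the sum of its supremum norm and its Lipschitz constant. For functions on $H$, or on a fixed compact part of $H\bs G$, the symbol $\|\cdot\|$ denotes the $C^1$-norm.

\begin{theorem}\label{PGT}
There is $\delta>0$ such that for every $h_0\in H$, every $\ph\in C^1(H)$ supported in $h_0H_1$ and every bounded Lipschitz function $\psi$ on $\Ga\bs G$,
\begin{multline*}
\sum_{(F,h)\in\CE}\tr\omega(\ga_{F,h})\,\ph(h)\int_F\psi\\
=\dim V_\omega^\Ga\ \mu(\psi)\int_H\ph(h)D(h)\,dh+O\big(\dim\omega\,\|\ph\|\,\|\psi\|\,J(h_0)^{1-\delta}\big).
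\end{multline*}
\end{theorem}

For the proof we keep $h_0$, $J$, $\Omega$, $k$ and $\eta=J^{-\sigma}$ as in Proposition \ref{trace}.

\subsection{The test function}
The map $(Hy,h)\mapsto y^{-1}hy$, with $h$ regular, is a covering of an open subset of $G$. Its group is the finite Weyl group $W=N_G(H)/H$, and its Jacobian is $D(h)$. Let $Y_t\subset H\bs G$ be the image of $\{\exp Y:Y\in\q,\ |Y|\le t\}$. Given bounded measurable functions $\beta$ supported in $Y_1$ and $\ph$ supported in $h_0H_1$, put
$$
f_{\beta,\ph}(g)=\sum_{\substack{(Hy,h),\ h\ {\rm regular}\\ y^{-1}hy=g}}\beta(Hy)\,\ph(h).
$$
This function is supported in $U_1h_0U_2$ and vanishes on every Cartan subgroup not conjugate to $H$.

\begin{lemma}\label{test}
The function $f=f_{\beta,\ph}$ has the following properties.
\begin{enumerate}
\item[(a)] $\int_Gf=\int\beta\cdot\int_H\ph D$.
\item[(b)] The elements which are not cuspidal contribute to $T_\omega(f,\psi)$ the amount
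$$
\sum_{(F,h)\in\CE}\tr\omega(\ga_{F,h})\,\ph(h)\int_{H\bs G}\beta(Hy)\int_F\psi(zy)\,dz\,dy.
$$
\item[(c)] Let $0<\eps\le1$. If $\beta$ and $\ph$ are $C^1$, and $|1-\alpha|\ge\eps$ on the support of $\ph$ for all roots $\alpha$, then
$$
|f-k*f*k|\ll\eta\,\eps^{-1}\|\beta\|\,\|\ph\|\,\1_{U_3h_0U_3}.
$$
\end{enumerate}
\end{lemma}

\prf Part (a) is Weyl's integration formula.

In (b) we may integrate over all of $\Ga\bs G$, by (\ref{support}). Substitute $x'=xy^{-1}$ in the equation $x^{-1}\ga x=y^{-1}hy$. The sum over $\ga$ and $(Hy,h)$ turns into a sum over the pairs $(x'H,h)$ for which $\ga=x'hx'^{-1}$ lies in $\Ga$ and is not cuspidal. The summand is $\tr\omega(\ga)\ph(h)\beta(Hx'^{-1}x)$. By Lemma \ref{walls}, the $\Ga$-orbits of these pairs are the elements of $\CE$. The stabilizer of a pair is $\Ga\cap x'Hx'^{-1}$, and unfolding gives the formula.

In (c) the function $f$ is $C^1$. Vary $(y,h)$ along the curve $(\exp(tY)y,h\exp(tZ))$, with $Y\in\q$ and $Z\in\h$. At $t=0$, the velocity of $g=y^{-1}hy$ is given by
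$$
g^{-1}\dot g=\Ad(y^{-1})\big((1-\Ad h^{-1})Y+Z\big),\qquad
\dot gg^{-1}=\Ad(y^{-1})\big((\Ad h-1)Y+Z\big).
$$
We can take $y\in U_1$. On the support of $\ph$, the inverses of $1-\Ad h^{\pm1}$ on $\q$ have norm $O(\eps^{-1})$, however large $h$ may be. So the derivatives of $f$ along left invariant and right invariant vector fields of unit length at the identity are $O(\eps^{-1}\|\beta\|\|\ph\|)$. This implies (c).
\qed

\subsection{The walls}
Let $\chi:H\to\C^\times$ be a character with nonzero differential, and put
$$
H(\chi,\eps)=\{h\in h_0H_1:|\chi(h)-1|\le2\eps\}.
$$
For small $\eps$, the condition $h_0\exp Z\in H(\chi,\eps)$ with $|Z|\le1$ confines $d\chi(Z)$ to $O(1)$ discs of radius $O(\eps)$. Hence $Z$ lies in $O(1)$ slabs of width $O(\eps)$. It follows that $H(\chi,\eps)$ has volume $O(\eps)$ and is covered by $O(\eps^{1-\dim H})$ balls of radius $\eps$.

\begin{lemma}\label{thin}
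There is $\eps_0>0$, depending on $\chi$, such that for $\eta\le\eps\le\eps_0$,
$$
\sum_{\substack{(F,h)\in\CE\\ h\in H(\chi,\eps)}}\vol(F)\ll_\chi\eps J.
$$
For every $h_0$, the same sum taken over all $h\in h_0H_1$ is $O(J)$.
\end{lemma}

\prf Let $\beta$ and $\ph$ be the indicator functions of $Y_1$ and $H(\chi,\eps)$. Then $0\le f_{\beta,\ph}\le|W|\1_X$, where
$$
X=\{\exp(-Y)\,h\exp(Y):Y\in\q,\ |Y|\le1,\ h\in H(\chi,\eps)\}.
$$
The cuspidal elements make a nonnegative contribution to $T(f_{\beta,\ph})$. By Lemma \ref{test}(b) and Proposition \ref{trace}, our sum is therefore $O(\vol(U_\eta XU_\eta))$.

The set of parameters $(Y,h)$ is covered by $O(\eps^{1-d})$ balls of radius $\eps$. So $U_\eta XU_\eta$ is covered by the same number of sets $y^{-1}U_{C\eps}hU_{C\eps}\,y$ with $J(h)\asymp J$. Each has volume $O(\eps^dJ)$ by Lemma \ref{double}. This gives the first estimate. For the second, take $\ph=\1_{h_0H_1}$ and $X=U_2h_0U_2$.
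\qed

\subsection{The asymptotic formula}
{\bf Proof of Theorem \ref{PGT}:}
Normalize $\|\ph\|=\|\psi\|=1$. By the second part of Lemma \ref{thin} we may assume that $J$ is large. Put $\delta=\sigma/(d+3)$ and $\eps=J^{-\delta}$, so that $\eta=\eps^{d+3}$. Choose a smooth function $\theta:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and let
$$
\ph_1(h)=\ph(h)\prod_{\chi\in\CX}\theta\big(|\chi(h)-1|/\eps\big).
$$
Then $\|\ph_1\|\ll\eps^{-1}$. By Lemma \ref{thin} and the volume estimate preceding it, replacing $\ph$ by $\ph_1$ changes the sum and the main term in the theorem by $O(\eps J\dim\omega)$.

Choose a smooth $\beta\ge0$ of integral one, supported in $Y_\eps$, with $\|\beta\|\ll\eps^{-d}$. Let $f=f_{\beta,\ph_1}$. By Lemma \ref{walls}, no cuspidal element contributes to $T_\omega(f,\psi)$. In Lemma \ref{test}(b) we can take $y\in U_\eps$, and then $\psi(zy)=\psi(z)+O(\eps)$. Using Lemma \ref{thin} once more, we get
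$$
T_\omega(f,\psi)=\sum_{(F,h)\in\CE}\tr\omega(\ga_{F,h})\,\ph_1(h)\int_F\psi+O(\eps J\dim\omega).
$$
On the other hand, Lemma \ref{test}(c) gives $|f-k*f*k|\ll\eps\1_{U_3h_0U_3}$. Proposition \ref{trace} and Lemma \ref{double} give $T(\1_{U_3h_0U_3})\ll J$, and Lemma \ref{test}(a) gives $\int|f|\ll J$. So Proposition \ref{trace} yields
$$
T_\omega(f,\psi)=\dim V_\omega^\Ga\ \mu(\psi)\int_H\ph_1D+O(\eps J\dim\omega).
$$
Comparing the two expressions finishes the proof.
\qed

From now on $\delta$ denotes a positive number which may decrease from one statement to the next.

\begin{corollary}\label{convex}
Let $Q\subset\a$ be bounded and convex, and let $J(Q)$ be the supremum of $J$ on $\exp Q$. Then, uniformly in $Q$,
\begin{multline*}
\sum_{\substack{(F,h)\in\CE\\ h\in\exp(Q)B}}\tr\omega(\ga_{F,h})\int_F\psi\\
=\dim V_\omega^\Ga\ \mu(\psi)\int_{\exp(Q)B}D(h)\,dh+O\big(\dim\omega\,\|\psi\|\,J(Q)^{1-\delta}\big).
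\end{multline*}
\end{corollary}

\prf For $0<\eps\le1$ there are bounded functions $\ph,\ph'$ on $\a$ of $C^1$-norm $O(\eps^{-1})$ such that $|\1_Q-\ph|\le\ph'$ and $\ph'$ is supported within distance $3\eps$ of $\partial Q$. By convexity, this neighbourhood meets each unit ball in volume $O(\eps)$. Pull both functions back to $H$, split them by a partition of unity into $O((1+\log J(Q))^d)$ pieces, and apply Theorem \ref{PGT}. For $\ph'$ we take $\omega$ trivial and $\psi=1$. The error of each piece is $O(\dim\omega\,\|\psi\|J(Q)(\eps+\eps^{-1}J(Q)^{-\delta}))$. Now choose $\eps=J(Q)^{-\delta/2}$.
\qed

\section{Class numbers}
\subsection{Orders of arbitrary signature}
Let $\CO$ be an order in a number field $K$. Its \emph{class number} $h(\CO)$ is the number of classes modulo $K^\times$ of lattices in $K$ whose ring of multipliers is $\CO$. The invertible classes form the group $\Pic(\CO)$. For quadratic orders and for maximal orders all classes are invertible. We write $R(\CO)$ for the regulator and $w(\CO)$ for the number of roots of unity.

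Fix a signature $(r,s)$ of degree $n=r+2s$ and unit rank $l=r+s-1\ge1$. Let $\nu=(n_1,\dots,n_{l+1})$ be a sequence of $r$ ones and $s$ twos, and put $m_j=n_1+\dots+n_j$. A unit $u$ of $K$ is \emph{of type $\nu$} if it generates $K$, has norm one, and the infinite places can be numbered so that the $j$-th has degree $n_j$ and
$$
|u_1|>|u_2|>\dots>|u_{l+1}|.
$$
Here $u_j$ is the image of $u$ at the $j$-th place, and $|\cdot|$ is the usual absolute value on $\C$. For $T=(T_1,\dots,T_l)$ let $N_\CO(T)$ be the number of units of type $\nu$ in $\CO$ with
$$
J_j(u):=|u_j/u_{j+1}|^{m_j(n-m_j)}\le T_j,\qquad j=1,\dots,l.
$$
Finally, with $e=2$ if $r>0$ and $e=1$ if $r=0$, put
$$
c_\nu=\frac{2^s}{e\,n\prod_{j=1}^lm_j(n-m_j)}.
$$

\begin{theorem}\label{orders}
Let $\CO$ run through the isomorphism classes of orders in number fields of signature $(r,s)$. For $T_1,\dots,T_l\ge2$,
$$
\sum_\CO\frac{h(\CO)R(\CO)}{w(\CO)\,|\Aut\CO|}\,N_\CO(T)=c_\nu\,T_1\cdots T_l\,\Big(1+O\big((\min_jT_j)^{-\delta}\big)\Big).
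$$
\end{theorem}

\prf Let $E=E_1\times\dots\times E_{l+1}$, where $E_j$ is $\R$ or $\C$ and has dimension $n_j$. Identify $E$ with $\R^n$. Let $G=\SL_n(\R)$ and $\Ga=\SL_n(\Z)$, and let $H$ be the group of elements of norm one in $E$. Then $\Ga\bs G$ is the space of lattices of covolume one in $E$, and $H$ acts by multiplication.

The group $H$ has index $e$ in the group $H^\pm$ of elements of norm $\pm1$. On $H^\pm$, and by restriction on $H$, we use the product of the probability measure on the maximal compact subgroup of $H^\pm$ with $\prod_{j\le l}n_j\,d\log|u_j|$. For an order $\CO$ with $\CO\otimes\R=E$ this gives
$$
\vol(H^\pm/\CO^\times)=R(\CO)/w(\CO).
$$

Let $(F,u)\in\CE$. The characteristic polynomial of $u$ is integral. It is irreducible, since otherwise $\ga_{F,u}$ would be cuspidal. Conversely, let $u\in H$ have an integral irreducible characteristic polynomial, and put $K=\Q[u]\subset E$. The lattices fixed by $u$ are the $v\Lambda$, where $v\in E^\times$ and $\Lambda\subset K$ is a lattice whose ring of multipliers $\CO$ contains $u$. For each class of $\Lambda$, those of covolume one form a copy of $H^\pm/\CO^\times$, which is compact by Dirichlet's unit theorem. Therefore
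\begin{equation}\label{mass}
\sum_{F:\ (F,u)\in\CE}\vol(F)=\sum_{\Z[u]\subset\CO\subset K}\frac{h(\CO)R(\CO)}{w(\CO)}.
\end{equation}

Let $Q\subset\a$ be the box $1<J_j\le T_j$. A unit of type $\nu$ in an abstract order $\CO$ is carried into the chamber $|u_1|>\dots>|u_{l+1}|$ by exactly $2^s$ isomorphisms $\CO\otimes\R\to E$. The group $\Aut\CO$ acts freely on the pairs consisting of a unit and such an isomorphism. By (\ref{mass}), the sum in the theorem is $2^{-s}$ times the sum in Corollary \ref{convex}, with $\omega$ trivial and $\psi=1$.

It remains to compute the integral. On the chamber we have $J=J_1\cdots J_l$ and
$$
D(u)=J(u)\prod_{n_j=2}|1-u_j/\bar u_j|^2\ \Big(1+O\Big(\sum_j|u_{j+1}/u_j|\Big)\Big).
$$
Each factor $|1-u_j/\bar u_j|^2$ has mean value $2$, and $B$ has mass $1/e$. The relation $\sum_jn_j\log|u_j|=0$ gives
$$
\prod_{j\le l}n_j\,d\log|u_j|=\frac{2^s}n\prod_{j\le l}\frac{dJ_j}{m_j(n-m_j)J_j}.
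$$
So the integral is $2^sc_\nu T_1\cdots T_l$, up to a relative error of the stated size.
\qed

\subsection{Unit rank one}
For $n=2$ Theorem \ref{orders} gives back Sarnak's asymptotic formula. There are two further signatures of unit rank one. In the first of them the main term below is that of \cite{DH}.

\begin{corollary}\label{rankone}
For the orders in complex cubic fields,
$$
\sum_{R(\CO)\le x}h(\CO)=\li(e^{3x})+O(e^{(3-\delta)x}).
$$
For the orders in totally complex quartic fields without real quadratic subfield,
$$
\sum_{R(\CO)\le x}h(\CO)=\frac12\li(e^{4x})+O(e^{(4-\delta)x}).
$$
\end{corollary}

The excluded quartic fields are the CM fields. They have to be left out, as infinitely many of them have bounded regulator.

\medskip
\prf In the cubic case take $\nu=(1,2)$. Then $c_\nu=1/6$, $w(\CO)=2$, the group $\Aut\CO$ is trivial, and $N_\CO(e^{3x})=\lfloor x/R(\CO)\rfloor$. Hence
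$$
\sum_\CO h(\CO)R(\CO)\lfloor x/R(\CO)\rfloor=\tfrac13e^{3x}+O(e^{(3-\delta)x}).
$$

In the quartic case $c_\nu=1/4$. We first show that the fields with a quadratic subfield are negligible in Theorem \ref{orders}. If the subfield is real, $u/\bar u$ is a root of unity in $K$, so $(u_1/\bar u_1)^{120}=1$. If it is imaginary, the relative norm of $u$ is a twelfth root of unity, and this norm is a product of two eigenvalues of $u$. In either case $u$ lies in the kernel of one of finitely many characters with nonzero differential. Lemma \ref{thin}, with $\eps=\eta$, bounds the contribution by $O(e^{(4-\delta)x})$.

Orders in all other quartic fields have no nontrivial automorphisms, so we may drop the weight $1/|\Aut\CO|$. If $K$ has no real quadratic subfield, every unit of infinite order generates $K$, and $N_\CO(e^{4x})=2w(\CO)\lfloor x/R(\CO)\rfloor$. Hence
$$
\sum_\CO h(\CO)R(\CO)\lfloor x/R(\CO)\rfloor=\tfrac18e^{4x}+O(e^{(4-\delta)x}).
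$$

In both cases the left hand side is $\sum_{m\ge1}\vartheta(x/m)$, where $\vartheta(x)=\sum_{R(\CO)\le x}h(\CO)R(\CO)$. The regulators are bounded below, so the terms with $m\ge2$ contribute $O(xe^{nx/2})$. Partial summation removes the regulator.
\qed

\subsection{Picard groups and maximal orders}
Let $n\ge3$. For $\ga\in\SL_n(\Z_p)$ with distinct eigenvalues put $\CO_\ga=\Q_p[\ga]\cap M_n(\Z_p)$. Let $\rho_p$ be the Haar probability that $\Z_p^n$ is a free $\CO_\ga$-module, and let $\rho_p'$ be the probability that $\CO_\ga$ is a maximal order.

\begin{theorem}\label{fields}
The products $\rho=\prod_p\rho_p$ and $\rho'=\prod_p\rho_p'$ converge to positive numbers. Let $T_1,\dots,T_l$ tend to infinity independently.
\begin{enumerate}
\item[(a)] In every signature,
$$
\sum_\CO\frac{|\Pic(\CO)|\,R(\CO)}{w(\CO)\,|\Aut\CO|}\,N_\CO(T)\sim\rho\,c_\nu\,T_1\cdots T_l.
$$
\item[(b)] If $(r,s)$ is $(3,0)$, $(1,1)$ or $(0,2)$, and $K$ runs through the number fields of this signature, then
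$$
\sum_K\frac{h_KR_K}{w_K\,|\Aut K|}\,N_{\CO_K}(T)\sim\rho'c_\nu\,T_1\cdots T_l.
$$
\end{enumerate}
In particular, $\sum_{R_K\le x}h_K$ is asymptotic to $\rho'e^{3x}/(3x)$ for complex cubic fields, and to $\rho'e^{4x}/(8x)$ for totally complex quartic fields without real quadratic subfield.
\end{theorem}

The proof is a sieve, for which we need two lemmas. In this subsection $f$ denotes a polynomial
$$
f=X^n+a_1X^{n-1}+\dots+a_{n-1}X+(-1)^n
$$
with integer coefficients. We call $f$ \emph{singular at $p$} if $f\in(p,\phi)^2$ for a monic $\phi$ which is irreducible modulo $p$. This is a condition modulo $p^2$. For separable $f$, Dedekind's criterion says that it holds if and only if the order $\Z_p[X]/(f)$ is not maximal.

\begin{lemma}\label{poly}
Let $p>n$ and $1\le j<n$, and fix all coefficients other than $a_j$.
\begin{enumerate}
\item[(a)] The $a_j$ for which $f$ is singular at $p$ lie in at most $n$ classes modulo $p^2$.
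\item[(b)] The $a_j$ for which $f$ has a triple root modulo $p$ lie in at most $n$ classes modulo $p$. There are none unless $p$ divides the value of a fixed nonzero polynomial $\Delta_j$ in the other coefficients.
\end{enumerate}
\end{lemma}

\prf The polynomial $g=Xf'-(n-j)f$ does not involve $a_j$ and has degree $n$ modulo $p$. A multiple irreducible factor $\phi$ of $f$ modulo $p$ divides $g$, so there are at most $n$ possibilities for it. Also $\phi\ne X$, so $X$ is a unit modulo $(p,\phi)^2$. Hence the condition $f\in(p,\phi)^i$ determines $a_j$ modulo $p^i$, for $i=1,2$. A triple root of $f$ is a double root of $g$. So we can take for $\Delta_j$ the discriminant of $g$, which is nonzero at $a_1=\dots=a_{n-1}=0$.
\qed

The next lemma is a simple version of a bound of Yun \cite{Yun}, and the proof follows his idea of counting ideals.

\begin{lemma}\label{local}
Let $f$ be separable, and let $M$ be the maximal order containing $M_0=\Z_p[X]/(f)$, with $[M:M_0]=p^m$. Let $N_p(f)$ be the number of $M_0$-lattices $\Lambda\subset M$ with $\Lambda M=M$. Then $N_p(f)=1$ if $m=0$, and in general $N_p(f)\ll_n(m+1)^{n+1}p^m$.
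\end{lemma}

\prf The case $m=0$ is clear. We first count the ideals $I\subset M_0$ of index $p^t$. Such an ideal has a basis $w_0,\dots,w_{n-1}$, where $w_i$ has leading term $p^{e_i}X^i$ and $\sum e_i=t$. Let $I_i$ be the span of $w_0,\dots,w_{i-1}$. From $Xw_{i-1}\in I$ we get $e_i\le e_{i-1}$ and
$$
p^{e_{i-1}-e_i}w_i\in Xw_{i-1}+I_i.
$$
This leaves at most $p^{i(e_{i-1}-e_i)}$ choices for $w_i$ modulo $I_i$. Since $\sum_ii(e_{i-1}-e_i)\le t$, there are at most $(t+1)^np^t$ ideals. The trace dual of $M_0$ is a free $M_0$-module, so the same bound holds for the $M_0$-lattices containing $M_0$ with index $p^t$.

Let $b\ge0$ be minimal with $p^{b+1}\ge2n$, and put $M'=\{v\in M:p^b\in vM\}$. The ring $M$ is a product of at most $n$ discrete valuation rings $(M_j,\mathfrak p_j)$, and $v\notin M'$ means $v_j\in p^b\mathfrak p_j$ for some $j$. If $\Lambda M=M$, the image of $\Lambda$ in $M_j/p^b\mathfrak p_j$ contains a unit, and so has at least $p^{b+1}$ elements. Thus at least half of $\Lambda$ lies in $M'$. With $\vol(M)=1$ we obtain
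$$
N_p(f)\le2\sum_\Lambda[M:\Lambda]\vol(\Lambda\cap M')\le2\sup_{v\in M'}\sum_{vM_0\subset\Lambda\subset M}[M:\Lambda].
$$
As $[M:vM_0]\le p^{bn+m}$, the last sum is at most $p^{bn+m}\sum_{t\le bn+m}(t+1)^n$. Finally, $p^b<2n$.
\qed

We use the setting of the proof of Theorem \ref{orders}. Call $(F,u)\in\CE$ \emph{good at $p$} if $\ga_{F,u}$ satisfies the condition defining $\rho_p$ in case (a), or $\rho_p'$ in case (b). Otherwise call it \emph{bad at $p$}. The \emph{mass} of a subset of $\CE$ is the sum of the volumes of its orbits. The sums in Theorem \ref{fields} are $2^{-s}$ times the mass of the pairs with $u\in\exp(Q)B$ which are good at all primes.

We will need congruence conditions. Let $\Sigma$ be a conjugation invariant subset of $\bar\Ga=\SL_n(\Z/q)$, and write $\1_\Sigma=\sum_\omega c_\omega\tr\omega$ with irreducible $\omega$. The coefficient of the trivial character is $|\Sigma|/|\bar\Ga|$, and Cauchy's inequality gives $\sum|c_\omega|\dim\omega\le|\bar\Ga|^{1/2}$. So if we impose $\ga_{F,u}\in\Sigma$ in Theorem \ref{PGT} or Corollary \ref{convex}, the main term is multiplied by $|\Sigma|/|\bar\Ga|$ and the remainder by at most $q^{n^2/2}$. This is uniform in $q$, because $n\ge3$.

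\begin{proposition}\label{tail}
In either case of Theorem \ref{fields}, let $z>n$ and $J=J(h_0)$. The pairs with $u\in h_0H_1$ which are good at all $p\le z$, but bad at some $p>z$, have mass $O(J/z)+o(J)$ as $J\to\infty$.
\end{proposition}

\prf If a pair is bad at $p$, the characteristic polynomial $f$ of $u$ is singular at $p$. We claim that this happens for a proportion $O(p^{-2})$ of $\SL_n(\Z/p^2)$. The matrices without a cyclic vector form a subvariety of codimension three, so those with no cyclic vector modulo $p$ have proportion $O(p^{-3})$. The others with a given $f$ form a single $\GL_n(\Z/p^2)$-conjugacy class, of size $O(p^{2n^2-2n})$. By Lemma \ref{poly}(a) there are $O(p^{2n-4})$ singular $f$ modulo $p^2$, and the claim follows.

By Theorem \ref{PGT}, the pairs which are bad at $p$ have mass $O(p^{-2}J+p^{n^2}J^{1-\delta})$. Summation takes care of the primes $z<p\le P:=J^{\delta/(n^2+2)}$. It remains to bound the pairs which are good at all $p\le P$ and bad at some $p>P$.

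Let $|\lambda_1|\ge\dots\ge|\lambda_n|$ be the absolute values of the eigenvalues of $h_0$. The coefficients of $f$ lie in a box $|a_j|\ll B_j:=|\lambda_1\cdots\lambda_j|$, and
$$
B_1\cdots B_{n-1}=V:=J^{1/2}.
$$
The sequence $\log B_j$ is concave and vanishes for $j=0$ and $j=n$. Hence $B_j\ge V^{1/n^2}$ for $0<j<n$. Each $f$ belongs to $O(1)$ periods $u$.

To bound the mass belonging to one $u$, sort the lattices $\Lambda$ in (\ref{mass}) by the class of $\Lambda\CO_K$. For a given ideal there are $\prod_pN_p(f)$ lattices which generate it. The $\CO_K^\times$-orbit of $\Lambda$ has $[\CO_K^\times:\CO^\times]$ elements. So (\ref{mass}) equals $h_KR_Kw_K^{-1}\prod_pN_p(f)$. Let $\res_K$ be the residue of $\zeta_K$ at $1$, and write $[\CO_K:\Z[u]]=\prod p^{m_p}$. The discriminant of $f$ has absolute value $D(u)\ll V^2$. By the class number formula, the mass belonging to $u$ is
\begin{equation}\label{weight}
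\ll V\res_K\prod_pN_p(f)\,p^{-m_p}.
\end{equation}
By Lemma \ref{local}, the divisor bound and the standard estimate $\res_K\ll(\log V)^{n-1}$, this is at most $V^{1+o(1)}$.

\emph{Case (a).} Suppose that $f$ has no triple root modulo $p$. Then $\Z_p[X]/(f)$ is a product of orders of rank at most two over unramified extensions of $\Z_p$. Over such orders every lattice is free over its ring of multipliers, so the pair is good at $p$.

We therefore count the $f$ with a triple root modulo some $p>P$, as in Ekedahl's sieve \cite{Ek}. There are $O(V^{1-1/n^2})$ polynomials in the box with $\Delta_1=0$. A nonzero value of $\Delta_1$ has $O(\log V)$ prime factors. By Lemma \ref{poly}(b), each factor $p>P$ allows $O(B_1/P+1)$ values of $a_1$. The total number of polynomials is thus $O(V^{1-c})$ for some $c>0$, and their mass is $o(V^2)=o(J)$.

\emph{Case (b).} Only orders which are maximal at all $p\le P$ occur, so in (\ref{weight}) we may replace $N_p(f)$ by $1$ at these primes. Since $\sum_{p>P}m_p=O(1)$, the mass belonging to $u$ is $O(V\res_K)$.

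Next we count the irreducible $f$ which are singular at some $p>P$. We split the range of $p$ in the manner of Hooley \cite{Ho}, at $P'=V^{1/2}(\log V)^{1/3}$. In the three signatures at hand some $B_j$ is at least $V^{1/2}$. For $n=3$ this is obvious, and in signature $(0,2)$ we have $B_2=B_1B_3$. By Lemma \ref{poly}(a), the primes up to $P'$ account for
$$
\ll\frac V{B_j}\sum_{P<p\le P'}\Big(\frac{B_j}{p^2}+1\Big)\ll\frac VP+\frac{V^{1/2}P'}{\log P'}\ll V(\log V)^{-2/3}
$$
polynomials. If $p>P'$, the field $K$ has discriminant $O(V^2/P'^2)$. The number of cubic or quartic fields of discriminant at most $X$ in absolute value is $O(X)$; see \cite{DaHe}, \cite{Bh} and the references there. Each field has $O(1)$ units in $h_0H_1$, because the quotient of two of them has bounded height. So these primes also account for $O(V(\log V)^{-2/3})$ polynomials.

It remains to control $\res_K$. Hecke's integral representation of $\zeta_K$ has a positive remainder, which gives
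$$
\res_K\ll_n t\,|d_K|^{t/2}\zeta_K(1+t),\qquad0<t\le1.
$$
Put $t=1/\log V$, $y=V^{1/(4n^2)}$ and $y_0=(\log V)^5$. Let $r_f(p)$ be the number of roots of $f$ modulo $p$. Apart from the $O(\log V)$ primes dividing the discriminant of $f$, this is the number of primes of degree one above $p$. The Euler product and Mertens' theorem now give
$$
\res_K\ll(\log y_0)^{n-1}e^{Z(f)},\qquad Z(f)=\sum_{y_0<p\le y}\frac{r_f(p)-1}p.
$$
As $a_1$ varies modulo $p$, the mean of $r_f(p)-1$ is $-1/p$, because each nonzero residue is a root for exactly one $a_1$. By the Chinese remainder theorem, the mean of $Z(f)^2$ over the box is $O(y_0^{-1}+y^2/B_1)=O(y_0^{-1})$. So $\res_K\ll(\log\log V)^3$ with $O(V/y_0)$ exceptions, and for these $\res_K\ll(\log V)^3$. The mass in question is therefore
$$
\ll V^2\big((\log\log V)^3(\log V)^{-2/3}+(\log V)^{-2}\big),
$$
which is $o(J)$.
\qed

\noindent{\bf Proof of Theorem \ref{fields}:}
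Let $\ga\in\SL_n(\Z_p)$ have distinct eigenvalues. For $\ga'$ close to $\ga$, the algebras $\Q_p[\ga]$ and $\Q_p[\ga']$ are conjugate under $\GL_n(\Z_p)$. So both local conditions are locally constant outside a closed null set. They hold for diagonal matrices, whence $\rho_p,\rho_p'>0$. The first step of the last proof shows that both numbers are $1-O(p^{-2})$. Thus $\rho,\rho'>0$.

Fix $z>n$. Being good at all $p\le z$ can be approximated from inside and from outside by conjugation invariant congruence conditions. By Corollary \ref{convex}, the pairs with $u\in\exp(Q)B$ which have this property carry asymptotically the proportion $\prod_{p\le z}\rho_p$, respectively $\prod_{p\le z}\rho_p'$, of the total mass.

Since $J=J_1\cdots J_l$ on the chamber, we can cover $\exp(Q)B$ by sets $h_0H_1$ of bounded overlap with $\sum J(h_0)\ll T_1\cdots T_l$. By Proposition \ref{tail}, the conditions at the remaining primes change the proportion by $O(1/z)+o(1)$. Letting $z$ tend to infinity proves (a) and (b). The last assertion follows from (b) by the argument of Corollary \ref{rankone}.
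\qed

\begin{thebibliography}{99}
\small

\bibitem{Bh} {\bf Bhargava, M.:} {\it The density of discriminants of quartic rings and fields.} Ann. of Math. 162, 1031--1063 (2005).

\bibitem{Bo} {\bf Borel, A.:} {\it Introduction aux groupes arithm\'etiques.} Hermann, Paris 1969.

\bibitem{DL} {\bf Dang, N.-T.; Li, J.:} {\it Equidistribution and counting of periodic flat tori.} arXiv:2202.08323.

\bibitem{DaHe} {\bf Davenport, H.; Heilbronn, H.:} {\it On the density of discriminants of cubic fields II.} Proc. Roy. Soc. London A 322, 405--420 (1971).

\bibitem{D02} {\bf Deitmar, A.:} {\it Class numbers of orders in cubic fields.} J. Number Theory 95, 150--166 (2002).

\bibitem{D04} {\bf Deitmar, A.:} {\it A prime geodesic theorem for higher rank spaces.} Geom. Funct. Anal. 14, 1238--1266 (2004).

\bibitem{D07} {\bf Deitmar, A.:} {\it A higher rank Lefschetz formula.} J. Fixed Point Theory Appl. 2, 1--40 (2007).

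\bibitem{D09} {\bf Deitmar, A.:} {\it A prime geodesic theorem for higher rank II: singular geodesics.} Rocky Mountain J. Math. 39, 485--507 (2009).

\bibitem{D11} {\bf Deitmar, A.:} {\it Holomorphic torsion and closed geodesics.} J. Fixed Point Theory Appl. 9, 25--53 (2011).

\bibitem{DGS} {\bf Deitmar, A.; Gon, Y.; Spilioti, P.:} {\it A prime geodesic theorem for $\SL_3(\Z)$.} Forum Math. 31, 1179--1201 (2019).

\bibitem{DH} {\bf Deitmar, A.; Hoffmann, W.:} {\it Asymptotics of class numbers.} Invent. Math. 160, 647--675 (2005).

\bibitem{DP} {\bf Deitmar, A.; Pavey, M.:} {\it Class numbers of orders in complex quartic fields.} Math. Ann. 338, 767--799 (2007).

\bibitem{Ek} {\bf Ekedahl, T.:} {\it An infinite version of the Chinese remainder theorem.} Comment. Math. Univ. St. Paul. 40, 53--59 (1991).

\bibitem{EM} {\bf Eskin, A.; Mirzakhani, M.:} {\it Counting closed geodesics in moduli space.} J. Mod. Dyn. 5, 71--105 (2011).

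\bibitem{GR} {\bf Garland, H.; Raghunathan, M.S.:} {\it Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups.} Ann. of Math. 92, 279--326 (1970).

\bibitem{GGW} {\bf Guedes Bonthonneau, Y.; Guillarmou, C.; Weich, T.:} {\it SRB measures for Anosov actions.} J. Differential Geom. 128 (2024).

\bibitem{Ho} {\bf Hooley, C.:} {\it On the power free values of polynomials.} Mathematika 14, 21--26 (1967).

\bibitem{Ju} {\bf Juhl, A.:} {\it Cohomological theory of dynamical zeta functions.} Progress in Mathematics 194, Birkh\"auser, Basel 2001.

\bibitem{KaSp} {\bf Katok, A.; Spatzier, R.:} {\it First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity.} Publ. Math. IHES 79, 131--156 (1994).

\bibitem{KS} {\bf Kelmer, D.; Sarnak, P.:} {\it Strong spectral gaps for compact quotients of products of ${\rm PSL}(2,\R)$.} J. Eur. Math. Soc. 11, 283--313 (2009).

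\bibitem{KM} {\bf Kleinbock, D.; Margulis, G.:} {\it Logarithm laws for flows on homogeneous spaces.} Invent. Math. 138, 451--494 (1999).

\bibitem{Ma} {\bf Margulis, G.:} {\it Discrete subgroups of semisimple Lie groups.} Springer 1991.

\bibitem{MMO} {\bf Margulis, G.; Mohammadi, A.; Oh, H.:} {\it Closed geodesics and holonomies for Kleinian manifolds.} Geom. Funct. Anal. 24, 1608--1636 (2014).

\bibitem{Ra} {\bf Raulf, N.:} {\it Asymptotics of class numbers for progressions and for fundamental discriminants.} Forum Math. 21, 221--257 (2009).

\bibitem{Sa} {\bf Sarnak, P.:} {\it Class numbers of indefinite binary quadratic forms.} J. Number Theory 15, 229--247 (1982).

\bibitem{SW} {\bf Sarnak, P.; Wakayama, M.:} {\it Equidistribution of holonomy about closed geodesics.} Duke Math. J. 100, 1--57 (1999).

\bibitem{Yun} {\bf Yun, Z.:} {\it Orbital integrals and Dedekind zeta functions.} In: The legacy of Srinivasa Ramanujan, Ramanujan Math. Soc. Lect. Notes Ser. 20, 399--420 (2013).

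\end{thebibliography}
\end{document}
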